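\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{xcolor,enumitem}
\usepackage[colorlinks=true,allcolors=blue!45!black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\allowdisplaybreaks
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
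\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\title[Stationary harmonic maps into Alexandrov spaces]{On the regularity of stationary harmonic maps into Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the partial regularity theorem of Evans and Bethuel to singular targets with curvature bounded below. In every dimension $n\geq3$, a stationary harmonic map from a domain of $\R^n$ into a noncollapsed Alexandrov space is H\"older continuous outside a closed set of zero $(n-2)$-dimensional measure. The small energy threshold and the H\"older estimate depend only on the dimensions and on the lower bounds for curvature and volume, which is new also for smooth targets. The main step is an inequality of Michael--Simon type, which bounds the energy of a stationary map in terms of the total variation of its Laplacian.
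\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$ be open and let $(Y,\sd)$ be a complete Alexandrov space of finite dimension and curvature at least $-1$. A map $u\in H^1_\loc(\Om;Y)$ pulls the metric of $Y$ back to a field $A$ of nonnegative symmetric matrices; see Section~\ref{sec notation}. We study critical points of the energy
\begin{equation}\label{eq energy}
 J(u)=\int_\Om e\,dx,\qquad e=\tr A.
\end{equation}
The admissible targets include convex hypersurfaces, orbit spaces of isometric actions of compact groups on closed manifolds, and limits of Riemannian manifolds with a common lower bound on sectional curvature.

When $Y$ is a closed smooth manifold, a stationary harmonic map is smooth outside a closed $\HH^{n-2}$-null set. This was proved by Evans \cite{Evans} for spheres and by Bethuel \cite{Bethuel} in general; Rivi\`ere and Struwe \cite{RS} later treated $C^2$ submanifolds. These proofs rest on a compensation structure in the Euler--Lagrange system, and their constants depend on two-sided bounds for the geometry of the target. For singular targets, the theory has mostly concerned minimizers. These are Lipschitz if the target has nonpositive curvature \cite{GS,KS}, and H\"older continuous on planar domains if the target satisfies a quadratic isoperimetric inequality \cite{LW2}.

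Much less is known about critical points when the target has singularities of positive curvature. The model case is Almgren's space of unordered $Q$-tuples, a nonnegatively curved cone. H\"older continuity of stationary maps into this space was proved by Hirsch and Spolaor \cite{HS} for $n=2$, and only very recently by Lee \cite{Lee} for $n\geq3$. Lee's proof uses special features of this target: there are coordinates in which the energy is exactly Euclidean, and suitable sums of these coordinates are subharmonic. To our knowledge, the validity of the Evans--Bethuel theorem for general Alexandrov targets has remained open. We prove that it holds, with uniform constants. Recall that $f:Y\to\R$ is \emph{$\lambda$-concave} if $f(c(t))-\lambda t^2/2$ is concave along every unit speed geodesic $c$.

\begin{theorem}\label{thm main}
Let $\Om\subset\R^n$ be open, $n\geq3$, and let $Y$ be a complete $m$-dimensional Alexandrov space of curvature at least $-1$ with $\HH^m(B_1(p))\geq v>0$ for all $p\in Y$. Suppose that $u\in H^1_\loc(\Om;Y)$ satisfies
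\begin{enumerate}[label=(\roman*)]
\item for every $X\in\Lip_c(\Om;\R^n)$,
\begin{equation}\label{eq stationarity}
 \int_\Om T:DX\,dx=0,\qquad\mbox{where }T=eI-2A;
\end{equation}
\item for every $\lambda\geq0$ and every $\lambda$-concave $f\in\Lip_c(Y)$,
\begin{equation}\label{eq outer}
 \Delta(f\circ u)\leq\lambda e\qquad\mbox{in the sense of distributions.}
\end{equation}
\end{enumerate}
Then $u$ is locally H\"older continuous outside a relatively closed set $\Sigma$ with $\HH^{n-2}(\Sigma)=0$. More precisely, there are positive constants $\eps_0,\alpha,C$, depending only on $n,m,v$, such that if $B_{2R}(x_0)\subset\subset\Om$ and $R^{2-n}\int_{B_{2R}(x_0)}e\leq\eps_0$, then
\begin{equation}\label{eq mainbound}
 R^{2\alpha}[u]_{C^\alpha(B_R(x_0))}^2\leq CR^{2-n}\int_{B_{2R}(x_0)}e\,dx.
\end{equation}
\end{theorem}

We call a map satisfying (i) and (ii) \emph{stationary harmonic}. Condition (i) is criticality under inner variations. Condition (ii) is a weak form of criticality under outer variations, and it holds for all weakly harmonic maps when $Y$ is smooth; see Section~\ref{sec sharp}. Thus, for smooth targets, the threshold in Bethuel's theorem depends neither on an upper curvature bound nor on the injectivity radius. The volume hypothesis holds, for some $v$, whenever $Y$ is compact.

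If $Y$ is a cone, one can also vary $u$ by dilations of the target. Criticality under these variations removes the singular set.

\begin{corollary}\label{cor cones}
Let $Y$ be a finite-dimensional Euclidean cone of nonnegative curvature with vertex $o$. If $u:\Om\to Y$ is stationary harmonic and $\Delta\,\sd(u,o)^2=2e$, then $u$ is locally H\"older continuous in all of $\Om$.
\end{corollary}

\subsection{On the sharpness of the assumptions}\label{sec sharp}
We begin with the meaning of (ii). It is modeled on Ishihara's characterization of harmonic maps \cite{Ishihara} and on the definition of quasigeodesics by Perelman and Petrunin; see \cite[Section 5]{Petrunin}. Let $\Phi^t$ be the gradient flow of $f$, let $0\leq\eta\in C_c^\infty(\Om)$, and put $u_t(x)=\Phi^{t\eta(x)}(u(x))$ for $t\geq0$. By the distance estimate for gradient curves \cite[Lemma 2.1.4]{Petrunin}, the energy density of $u_t$ is at most
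\begin{equation*}
 e+2t\bigl(\lambda\eta e+\nabla(f\circ u)\cdot\nabla\eta\bigr)+O(t^2)(1+e).
\end{equation*}
Hence (ii) holds as soon as these deformations do not decrease the energy to first order. If $Y$ is smooth and $u$ is weakly harmonic, then $\Delta(f\circ u)=\sum_i\nabla^2f(\partial_iu,\partial_iu)$ for $f\in C_c^\infty(Y)$, and (ii) follows by the smoothing procedure of Greene and Wu \cite{GW}.

Condition (i) cannot be omitted, because of Rivi\`ere's everywhere discontinuous weakly harmonic maps \cite{Riviere}. The threshold $\eps_0$ must depend on $v$: the map $tx/|x|$ from $\R^3$ to the sphere of radius $t$ is stationary harmonic and discontinuous, and its energy in the unit ball is of order $t^2$. The same map shows that a bound on Ricci curvature would not suffice. Indeed, the rescalings of the Eguchi--Hanson metric are Ricci flat and uniformly noncollapsed, and they contain arbitrarily small totally geodesic round two-spheres.

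Finally, the conformal parametrization of the flat cone of angle $2\pi a$, $0<a<1$, extended constantly in $n-2$ variables, is stationary harmonic and no better than $C^a$. Thus Lipschitz regularity fails, and $\alpha$ must depend on $v$.

\subsection{Proof strategy}
A volume argument going back to Perelman \cite{Perelman} provides finitely many semiconvex functions on $Y$ which detect every direction. Composing them with $u$, we obtain a Euclidean-valued map $w$ such that $A$ is comparable to $Dw^TDw$ and $\Delta w_i\geq-Ce$. We use nothing else about the target. The difficulty is to show that a sequence of such maps, normalized to have unit energy, cannot concentrate along a set of codimension two while $\Delta w$ tends to zero. For smooth targets, concentration is analyzed by Lin \cite{Lin} and by Naber and Valtorta \cite{NV}, but small energy regularity is an input of that analysis.

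We exclude concentration by means of Theorem~\ref{thm MS}. The enemy is a thin tube of energy surrounded by a logarithmic profile. Here we follow the scheme of Lee \cite{Lee}: scales are selected using the monotonicity formula and a dyadic martingale, the axis of the tube is approximated by a harmonic graph, and the angular stress of the logarithm is shown to be incompatible with stationarity.

Two new ingredients are needed. First, one must show that the energy outside the tube cannot cancel this angular stress. Lee uses an estimate for the Euclidean stress tensor of a Newtonian potential, which does not apply when $A$ is merely comparable to $Dw^TDw$. We show instead that the concentrated part of $T$ is almost nonnegative, by adapting the heat flow argument of Gennaioli and Rindler \cite{GR}; see also \cite[Section 3]{DGPR}. Second, in a curved target the flux of $Dw$ out of the tube may be much smaller than the energy of the tube. We therefore prove an estimate which is valid for every size of the flux and can be summed over all scales.

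\subsection{Organization of the paper}
Section~\ref{sec MS} contains the Michael--Simon type inequality and does not involve the target. In Section~\ref{sec holder}, we construct the map $w$ and deduce Theorem~\ref{thm main} and Corollary~\ref{cor cones}.

\subsection{Notation and conventions}\label{sec notation}
We set $k=n-2$ and write $A[\xi]=A\xi\cdot\xi$. The letters $c$ and $C$ stand for positive constants, whose dependence is specified in each section. The Euclidean ball $B_r(0)$ is denoted by $B_r$, or by $B_r^k$ in $\R^k$.

Sobolev maps into $Y$ are understood as in \cite{KS}. We use the following property \cite[Section 4]{LW}. For almost every $x$, there are a seminorm $\|\cdot\|_x$ and a set $E_x\ni x$ of density one at $x$ such that
\begin{equation}\label{eq md}
 \sd(u(x'),u(x''))=\|x'-x''\|_x+o(|x'-x|+|x''-x|)\qquad\mbox{for }x',x''\in E_x.
\end{equation}
This seminorm inherits the four-point comparison for curvature at least zero, and so it comes from a quadratic form; compare \cite[Section 11]{LW}. We define $A(x)$ by $A(x)[\xi]=\|\xi\|_x^2$.

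\section{An inequality of Michael--Simon type}\label{sec MS}

Fix $n\geq3$, $N\geq1$ and $\Lambda\geq1$. In this section, constants depend only on these three numbers unless we say otherwise. A \emph{stationary pair} in $\Om$ consists of a map $w\in H^1_\loc(\Om;\R^N)$ whose Laplacian is a Radon measure, and a measurable field $A$ of symmetric matrices satisfying \eqref{eq stationarity} and
\begin{equation}\label{eq comparable}
 \Lambda^{-1}|Dw\,\xi|^2\leq A[\xi]\leq\Lambda|Dw\,\xi|^2\qquad\mbox{almost everywhere, for all }\xi\in\R^n.
\end{equation}
As before, $e=\tr A$ and $T=eI-2A$. We write
\begin{equation*}
 \mu=e\,dx,\qquad\nu=\Delta w.
\end{equation*}

\begin{theorem}\label{thm MS}
Let $(w,A)$ be a stationary pair in $\Om$. If $B_{2R}(x_0)\subset\subset\Om$, then
\begin{equation}\label{eq MS}
 R^{2-n}\int_{B_R(x_0)}|Dw|^2\leq C\left(R^{2-n}|\Delta w|(B_{2R}(x_0))+R^{1-n}\int_{B_{2R}(x_0)}|Dw|\right)^2.
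\end{equation}
\end{theorem}

For a conformally parametrized surface, the energy is twice the area and $|\Delta w|$ is the mean curvature measure, so \eqref{eq MS} is an analogue of the inequality of Michael and Simon \cite{MS}. Without stationarity it fails for $w=\log\max\{x_1^2+x_2^2,t\}$ as $t\downarrow0$.

\subsection{Basic identities and monotonicity formulae}

For $r,b>0$, the rescaling
\begin{equation}\label{eq scaling}
 (w,A)\longmapsto\bigl(b^{-1}w(x_0+r\,\cdot),\ b^{-2}r^2A(x_0+r\,\cdot)\bigr)
\end{equation}
preserves stationary pairs. On corresponding sets, it multiplies $\mu$ by $b^{-2}r^{-k}$ and $\nu$ by $b^{-1}r^{-k}$. Define
\begin{equation*}
 \Theta(x,r)=r^{-k}\mu(B_r(x)),\qquad W(x,r)=r^{-n}\int_{B_r(x)}A(x')[x'-x]\,dx'.
\end{equation*}

\begin{lemma}[Monotonicity]\label{lemma mono}
If $B_r(x)\subset\subset\Om$ and $0<s<r$, then
\begin{equation}\label{eq mono}
 0\leq\Theta(x,r)-\Theta(x,s)=2\int_{B_r(x)\setminus B_s(x)}\frac{A(x')[x'-x]}{|x'-x|^n}\,dx'\leq2\Bigl(\frac rs\Bigr)^nW(x,r).
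\end{equation}
Moreover, for $0<\kappa<1$,
\begin{equation}\label{eq weighted}
 \sum_{j\geq0}\Theta(x,2^{-j}r)^{\kappa-1}W(x,2^{-j}r)\leq\frac1\kappa\Theta(x,r)^\kappa,
\end{equation}
where terms with $\Theta=0$ are understood to vanish.
\end{lemma}

\begin{proof}
Radial vector fields in \eqref{eq stationarity} give, for almost every $t\in(0,r)$,
\begin{equation*}
 k\,\mu(B_t(x))=t\int_{\partial B_t(x)}\bigl(e-2t^{-2}A[x'-x]\bigr),
\end{equation*}
and \eqref{eq mono} follows by integration. Put $r_j=2^{-j}r$ and $I_j=\sum_{i\geq j}W(x,r_i)$. Since $\sum_{r_i>t}r_i^{-n}\leq2t^{-n}$, the identity in \eqref{eq mono} gives $I_j\leq\Theta(x,r_j)$. The sum in \eqref{eq weighted} is therefore at most $\sum_jI_j^{\kappa-1}(I_j-I_{j+1})\leq\int_0^{I_0}t^{\kappa-1}dt$.
\end{proof}

Given orthogonal coordinates $x=(y,z)\in\R^k\times\R^2$, we write $\rho=|z|$ and $\CC_r=\{|y|<r,\ |z|<r\}$. We denote by $\Pi$ the projection onto the $z$ variables and by $e^\top=A:(I-\Pi)$ the energy density in the $y$ directions. Then
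\begin{equation}\label{eq trace}
 T:\Pi=2e^\top\geq0.
\end{equation}
If $\eta=\eta(y)$ and $\psi=\psi(z)$ are smooth and $\spt\eta\times\spt\psi$ is a compact subset of $\Om$, we can test \eqref{eq stationarity} with $\eta\nabla\psi-\psi\nabla\eta$. The mixed terms cancel because $T$ is symmetric, and we obtain
\begin{equation}\label{eq exchange}
 \int\eta\,T:D^2\psi=\int\psi\,T:D^2\eta.
\end{equation}

We also record two standard facts. Let $\sigma_1,\sigma_2$ be positive measures on a bounded open set $U$. If every point of $E$ is the center of a ball $B\subset U$ with $\sigma_1(B)<\sigma_2(B)$, then Besicovitch's covering theorem gives
\begin{equation}\label{eq besicovitch}
 \sigma_1(E)\leq C\sigma_2(U).
\end{equation}
Next, for a vector measure $\sigma$, set
\begin{equation*}
 \|\sigma\|_U=\sup\Bigl\{\Bigl|\int\phi\,d\sigma\Bigr|:\ \phi\in C_c(U),\ [\phi]_{C^{1/2}(\R^n)}\leq1\Bigr\}.
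\end{equation*}
Let $\Gamma$ be the fundamental solution of $\Delta$ and let $\zeta\in C_c^\infty(U)$. Convolution with $\nabla\Gamma$ maps $L^\infty(U)$ to $C^{1/2}$, so by duality
\begin{equation}\label{eq potential}
 \|D(\Gamma*(\zeta\sigma))\|_{L^1(U)}\leq C(U,\zeta)\|\sigma\|_U.
\end{equation}

\subsection{The sign of the concentrated stress}

In this subsection, $(w,A)$ is a stationary pair in a bounded open set $U$, and $U'$ is a compact subset with $\dist(U',\partial U)\geq1$. We assume that
\begin{equation}\label{eq smallU}
 \mu(U)\leq1,\qquad|\nu|(U)\leq\eps\leq1.
\end{equation}
We first show that each dyadic range of large values of $e$ carries little energy.

\begin{lemma}\label{lemma weak}
There is a constant $M_0\geq1$ such that $s\,|U'\cap\{e>s\}|\leq C\eps$ for every $s\geq M_0$.
\end{lemma}

\begin{proof}
Let $E$ be the set of $x\in U'$ such that $|\nu|(B_r(x))>\mu(B_r(x))$ for some $r\leq1$. By \eqref{eq besicovitch}, $s\,|E\cap\{e>s\}|\leq\mu(E)\leq C\eps$. For $x\in U'\setminus E$, monotonicity gives $|\nu|(B_r(x))\leq r^k$ for $r\leq1$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of the restriction of $|\nu|$ to $U$. Writing $w$ locally as a harmonic function plus a Newtonian potential and arguing as in \cite{Hedberg}, we find, for almost every $x\in U'\setminus E$,
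\begin{equation*}
 |Dw(x)|\leq C+C\int_0^1\frac{|\nu|(B_r(x))}{r^n}\,dr
 \leq C+C\int_0^\infty\min\{r^{-2},\mathcal M(x)\}\,dr\leq C+C\mathcal M(x)^{1/2}.
\end{equation*}
Hence $e\leq C(1+\mathcal M)$ on $U'\setminus E$, and the weak type inequality for $\mathcal M$ concludes the proof.
\end{proof}

The matrix $T$ has at most one negative eigenvalue, and all the other eigenvalues are at least as large in absolute value. In particular, $T$ is nonnegative whenever it is singular. The next lemma is a quantitative use of this observation.

\begin{lemma}[One-sided bound]\label{lemma sign}
Let $\Xi$ be a smooth field of symmetric matrices supported in $U'$, with $0\leq\Xi\leq I$ and $|\Delta\Xi|\leq1$. Then, for $M\geq M_0$,
\begin{equation}\label{eq sign}
 \int_{\{e>M\}}T:\Xi\geq-C\bigl(M^{-2/n}+\eps^{1/3}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(U;[0,1])$ with $\zeta=1$ on $U'$ and $|\nabla\zeta|\leq C$. We may assume that $\zeta^2e\not\equiv0$. Let $G_t$ be the heat kernel and define, on $\R^n\times(0,\infty)$,
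\begin{equation*}
 S=G_t*(\zeta^2e),\qquad P=\frac{G_t*(\zeta^2T)}S,\qquad f=G_t*(2\zeta\,T\nabla\zeta).
\end{equation*}
Gaussian decay justifies the integrations by parts below. By stationarity, $\diver(SP)=f$, that is, $P\nabla S=f-S\diver P$. By Cauchy--Schwarz, $\int_{\R^n}|f|^2/S\leq C$ at each time.

The eigenvalues of $P$ have the form $1-2a_i$, with $a_i\geq0$ and $\sum_ia_i=1$. If one of them equals $-b<0$, then all the others are at least $b$. In that case $P:\Xi\geq-b$ and $b|\xi|\leq|P\xi|$ for all $\xi$. Consequently, in all cases,
\begin{equation}\label{eq polar}
 (P:\Xi)|\nabla S|^2\geq-|\nabla S|\,|P\nabla S|\geq-C|\nabla S|\bigl(|f|+S|\nabla P|\bigr).
\end{equation}
We need two dissipation estimates:
\begin{equation}\label{eq dissipation}
 \int_0^\infty\!\!\int_{\R^n}S|\nabla P|^2\leq C,\qquad
 \int_0^\infty\!\!\int_{\R^n}g(S)|\nabla S|^2\leq\int_0^\infty g(s)\,ds,
\end{equation}
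where $g\geq0$ is bounded and integrable. The first follows by integrating $(\partial_t-\Delta)(S|P|^2)=-2S|\nabla P|^2$. The second follows from $(\partial_t-\Delta)\tilde g(S)=-g(S)|\nabla S|^2$, where $\tilde g''=g$ and $\tilde g(0)=\tilde g'(0)=0$, since $0\leq\tilde g(s)\leq s\int g$.

Let $L=\eps^{-2/3}$ and $M'=M\exp(L)$. Define $F$ by $F(0)=F'(0)=0$ and $F''(s)=(Ls)^{-1}\one_{(M,M')}(s)$, and put $H(s)=F(s)/s$. Then $H$ vanishes on $(0,M]$ and increases to one. Also $s^2H'(s)=\int_0^stF''(t)\,dt\leq s/L$. Thus $g=H'+F''$ satisfies
\begin{equation}\label{eq g}
 sg(s)\leq\frac2L,\qquad\int_0^\infty g=2.
\end{equation}
Since $S$ and $SP$ solve the heat equation,
\begin{equation*}
 (\Delta-\partial_t)\bigl(H(S)SP\bigr)=2SH'(S)\,\nabla S\cdot\nabla P+F''(S)|\nabla S|^2P.
\end{equation*}
We integrate this identity against $\Xi$ over $\R^n\times(0,t_1)$, with $t_1=M^{-2/n}\leq1$. At time $t_1$ we have $S\leq M$, and so $H(S)=0$. Using \eqref{eq polar}, and then \eqref{eq dissipation} and \eqref{eq g}, we obtain
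\begin{align*}
 \int H(e)\,T:\Xi
 &\geq-Ct_1-C\int_0^{t_1}\!\!\int_{\R^n}g(S)|\nabla S|\bigl(|f|+S|\nabla P|\bigr)\\
 &\geq-Ct_1-C\left(\frac1L\int_0^{t_1}\!\!\int_{\R^n}\Bigl(\frac{|f|^2}S+S|\nabla P|^2\Bigr)\right)^{1/2}
 \geq-C\bigl(M^{-2/n}+L^{-1/2}\bigr).
\end{align*}
Finally, $s(1-H(s))=s-F(s)\leq\min\{s,M'\}$. By Lemma~\ref{lemma weak} and the layer cake formula,
\begin{equation*}
 \int_{\{e>M\}}(1-H(e))\,|T:\Xi|\leq C\int_{U'\cap\{e>M\}}\min\{e,M'\}\leq C\eps(1+L).
\end{equation*}
With our choice of $L$, the last two estimates give \eqref{eq sign}.
\end{proof}

\subsection{The flux out of a thin tube}

From now on we fix
\begin{equation*}
 \kappa=\frac1{36n(n+2)}.
\end{equation*}
In the next lemma, $\beta$ measures the failure of homogeneity and $\gamma$ measures the flux of $Dw$. The bound $|\gamma|\leq C\beta$ is easy; what matters is the additional factor $\delta^\kappa$.

\begin{lemma}[Flux estimate]\label{lemma flux}
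For every $c_0>0$ there are $\delta_0,C>0$ with the following property. Let $(w,A)$ be a stationary pair in $B_{100}$ with $\mu(B_{100})\leq1$ and $\mu(B_2)\geq c_0$. Let $\beta>0$, $0<\delta\leq\delta_0$, $\gamma\in\R^N$ and $|\gamma|\leq\gamma'\leq\delta$. Assume that
\begin{gather}
 \int_{B_{20}}W(x,s)\,d\mu(x)\leq\frac{\beta^2}s\qquad\mbox{for }0<s\leq32,\label{eq pinching}\\
 \|\nu-\gamma\mu\|_{B_{20}}+\bigl\||\nu|-\gamma'\mu\bigr\|_{B_{20}}\leq\delta\beta.\label{eq proportional}
\end{gather}
Then $|\gamma|\leq C\delta^\kappa\beta$.
\end{lemma}

\begin{proof}
\emph{Preparations.} Constants in this proof may also depend on $c_0$, and we decrease $\delta_0$ whenever necessary. If $\beta\geq\delta^{1/2}$, then $|\gamma|\leq\delta^{1/2}\beta$ and we are done. Otherwise, we set
\begin{equation}\label{eq parameters}
 \theta=\delta^\kappa,\qquad s=\theta^{n+2},\qquad\rho_0=s^3,\qquad\mbox{so that}\qquad\delta=\rho_0^{12n},\qquad\beta\leq\rho_0^{6n}.
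\end{equation}
By monotonicity,
\begin{equation}\label{eq growth}
 \mu(B_r(x))\leq Cr^k\qquad\mbox{for }x\in B_{30}\mbox{ and }r\leq50.
\end{equation}

\medskip
\noindent\emph{Step 1: Concentration near a plane.}
Let $\bar x$ and $\mathsf C$ be the barycenter and the covariance matrix of the normalized restriction of $\mu$ to $B_2$. Then $\mathsf C$ has $k$ eigenvalues larger than a positive constant. Indeed, if its three smallest eigenvalues are at most $t^2\leq1$, half of the mass lies within distance $3t$ of a $(k-1)$-plane, and \eqref{eq growth} gives $c_0\leq Ct$. On the other hand, \eqref{eq pinching} at radius $32$ gives
\begin{equation*}
 \int_{B_{20}}\bigl(A[x-\bar x]+A:\mathsf C\bigr)\,dx=\fint_{B_2}\int_{B_{20}}A(x)[x-x']\,dx\,d\mu(x')\leq C\beta^2.
\end{equation*}
We move the origin to $\bar x$ and take the $y$ directions along eigenvectors for the $k$ largest eigenvalues. Then $\int_{B_{18}}(A[x]+e^\top)\leq C\beta^2$, and so $\int_{B_{18}}A[\Pi x]\leq C\beta^2$ as well. Testing \eqref{eq stationarity} with $(18^2-|x|^2)_+\Pi x$ and using \eqref{eq trace}, we find
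\begin{equation*}
 \int_{B_{18}}\rho^2e=\int_{B_{18}}\bigl((18^2-|x|^2)e^\top+2Ax\cdot\Pi x\bigr).
\end{equation*}
By Cauchy--Schwarz for the form $A$, we conclude that
\begin{equation}\label{eq flat}
 \int_{B_{18}}\bigl(e^\top+\rho^2e\bigr)\leq C\beta^2.
\end{equation}

\medskip
\noindent\emph{Step 2: The first two moments in $z$.}
Fix a smooth cutoff $\chi=\chi(z)$, equal to one for $\rho\leq8$ and supported in $\{\rho<9\}$. If $Z\in C_c^1(B_9^k;\R^k)$, testing with $\chi(z)Z(y)$ and using \eqref{eq flat} gives $|\int\chi\diver Z\,d\mu|\leq C\beta^2\|Z\|_{C^1}$. By Bogovski\u{\i}'s formula, every $\phi\in C_c^1(B_9^k)$ with zero integral is the divergence of such a field, with $\|Z\|_{C^1}\leq C\|\phi\|_{C^1}$. Fix $\phi_0\in C_c^\infty(B_9^k)$ with unit integral and let $\ell=\int\chi\phi_0\,d\mu$. It follows that
\begin{equation}\label{eq constancy}
 \Bigl|\int\chi(z)\phi(y)\,d\mu-\ell\int\phi\,dy\Bigr|\leq C\beta^2\|\phi\|_{C^1}\qquad\mbox{for }\phi\in C_c^1(B_9^k).
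\end{equation}
Since $\mu(B_5)\geq c_0$ and $\beta$ is small, we have $c\leq\ell\leq C$. Next we apply \eqref{eq exchange} with $\psi=z_i\chi$, whose Hessian vanishes for $\rho<8$. By \eqref{eq flat},
\begin{equation}\label{eq firstmoment}
 \Bigl|\int z\,\chi(z)\Delta\phi(y)\,d\mu\Bigr|\leq C\beta^2\|\phi\|_{C^2}\qquad\mbox{for }\phi\in C_c^\infty(B_9^k).
\end{equation}

\medskip
\noindent\emph{Step 3: A better plane at scale $\theta$.}
Let $\varphi\in C_c^\infty(B_1)$ be radial and nonnegative, with $\int_{\R^k}\varphi(y,0)\,dy=1$, and let $\varphi_s=s^{-k}\varphi(\cdot/s)$. For $y\in B_8^k$, set
\begin{equation*}
 g(y)=\frac1\ell\int\varphi_s(y'-y,0)\,z'\chi(z')\,d\mu(x').
\end{equation*}
By \eqref{eq flat}, $\|g\|_{L^1(B_8^k)}\leq C\beta$. By \eqref{eq firstmoment} and \eqref{eq parameters}, $\|\Delta g\|_{C^1(B_8^k)}\leq C\beta^2s^{-k-3}\leq C\beta$. Interior estimates give
\begin{equation}\label{eq gC2}
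 \|g\|_{C^2(B_7^k)}\leq C\beta.
\end{equation}

Let $x=(y,z)$ with $|y|\leq7$ and $|z|\leq s^2$. The field $x'\mapsto\varphi_s(x'-x)(x'-x)$ is the gradient of a function $\Phi$ with compact support, and $\int T\nabla\Phi=0$ by stationarity. In other words,
\begin{equation*}
 \int\varphi_s(x'-x)(x'-x)\,d\mu(x')=2\int\varphi_s(x'-x)A(x')(x'-x)\,dx'.
\end{equation*}
Since $|A\xi|^2\leq eA[\xi]$, Cauchy--Schwarz and \eqref{eq growth} yield
\begin{equation}\label{eq center}
 \Bigl|\int\varphi_s(x'-x)(z'-z)\,d\mu(x')\Bigr|\leq CsW(x,s)^{1/2}.
\end{equation}
We replace the kernel $\varphi_s(x'-x)$ by $\varphi_s(y'-y,0)\chi(z')$. The two differ by at most $Cs^{-k-1}|z'-z|$, and both vanish outside $\{|y'-y|<s,\ |z'|<9\}$. This set has $\mu$-measure at most $Cs^k+C\beta^2s^{-2}\leq Cs^k$. Hence the integral in \eqref{eq center} changes by at most
\begin{equation*}
 Cs^{-k-1}\bigl(\beta^2+s^k|z|^2\bigr)\leq Cs(\beta+|z|).
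\end{equation*}
By \eqref{eq constancy}, the new integral equals $\ell(g(y)-z)+O(\beta^2s^{-k-1}|z|)$. Therefore $|z-g(y)|\leq Cs(W(x,s)^{1/2}+\beta+|z|)$. Integrating and using \eqref{eq pinching} and \eqref{eq flat}, we obtain
\begin{equation}\label{eq graph}
 \int_{\{|y|\leq7,\ |z|\leq s^2\}}|z-g(y)|^2\,d\mu\leq Cs\beta^2.
\end{equation}

Let $V$ be the affine tangent plane to the graph of $g$ at $(0,g(0))$, and let $\tilde\rho=\dist(\cdot,V)$. Consider points with $|y|\leq2\theta$ and $|z|\leq3$. By \eqref{eq gC2}, we have $\tilde\rho\leq|z-g(y)|+C\beta\theta^2$ when $|z|\leq s^2$. When $|z|>s^2$, we have $\tilde\rho\leq C|z|$, and so $\rho_0\tilde\rho\leq Cs|z|^2$. Thus \eqref{eq growth}, \eqref{eq flat} and \eqref{eq graph} give
\begin{equation*}
 \int_{\{|y|\leq2\theta,\ |z|\leq3\}}\min\{\tilde\rho^2,\rho_0\tilde\rho\}\,d\mu\leq C(s+\theta^{k+4})\beta^2\leq C\theta^{n+2}\beta^2.
\end{equation*}
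We change coordinates once more, by a rigid motion within $C\beta$ of the identity, so that $V=\{z=0\}$. Estimate \eqref{eq flat} still holds on $B_{17}$, with a larger constant. Hence so does \eqref{eq constancy}, with a new $\ell\in[c,C]$. In addition, we now have
\begin{equation}\label{eq improved}
 \int_{\{|y|\leq\theta,\ \rho\leq2\}}\min\{\rho^2,\rho_0\rho\}\,d\mu\leq C\theta^{n+2}\beta^2.
\end{equation}

\medskip
\noindent\emph{Step 4: The logarithmic profile.}
For $\phi=\chi\phi_0$, condition \eqref{eq comparable} gives $|Dw\nabla\phi|^2\leq C(e^\top+\rho^2e)$. Hence $|\int\phi\,d\nu|\leq C\beta$. As $\int\phi\,d\mu=\ell$, it follows from \eqref{eq proportional} that
\begin{equation}\label{eq crude}
 |\gamma|\leq C\beta.
\end{equation}
Let $\HH_V$ be the restriction of $\HH^k$ to $V$. If $\phi\in C_c^1(\CC_8)$, we compare $\phi$ with $\chi(z)\phi(y,0)$ and deduce from \eqref{eq flat} and \eqref{eq constancy} that $|\int\phi\,d(\mu-\ell\HH_V)|\leq C\beta\|\phi\|_{C^1}$. Mollifying test functions at scale $\beta$, we get $\|\mu-\ell\HH_V\|_{\CC_7}\leq C\beta^{1/2}$. Thus $\sigma=\nu-\ell\gamma\HH_V$ satisfies
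\begin{equation*}
 \|\sigma\|_{\CC_7}\leq\delta\beta+C|\gamma|\beta^{1/2}\leq C\delta^{1/4}\beta.
\end{equation*}
Let $q=\Gamma*(\zeta\sigma)$, where $\zeta\in C_c^\infty(\CC_7)$ equals one on $\CC_6$. Then
\begin{equation}\label{eq profile}
 w=\frac{\ell\gamma}{2\pi}\log\rho+h+q\qquad\mbox{in }\CC_6,
\end{equation}
with $h$ harmonic. We claim that
\begin{equation}\label{eq remainders}
 \|Dq\|_{L^1(\CC_6)}\leq C\delta^{1/4}\beta,\qquad\|Dh\|_{L^\infty(\CC_3)}\leq C\beta.
\end{equation}
The first bound is \eqref{eq potential}. Together with \eqref{eq flat} and \eqref{eq crude}, it gives $\int_{\CC_6}\rho|Dh|\leq C\beta$. The supremum of a harmonic function is locally controlled by its $L^p$ norm for every $p>0$ \cite[Section 9]{FS}, so
\begin{equation*}
 \|Dh\|_{L^\infty(\CC_3)}\leq C\Bigl(\int_{\CC_6}|Dh|^{1/2}\Bigr)^2\leq C\int_{\CC_6}\rho|Dh|\int_{\CC_6}\rho^{-1}\leq C\beta.
\end{equation*}

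\medskip
\noindent\emph{Step 5: An upper bound for the angular stress.}
Let $a$ be a smooth concave function with $a(t)=t$ on $[0,1]$ and $a=3/2$ on $[2,\infty)$. Put $\psi_0(z)=\int_0^\rho\rho_0\,a(t/\rho_0)\,dt$, and let $\tau$ be the unit angular vector in the $z$ plane. Then $0\leq\psi_0\leq2\min\{\rho^2,\rho_0\rho\}$ and
\begin{equation*}
 D^2\psi_0=a'(\rho/\rho_0)\,\Pi+\Psi\,\tau\otimes\tau,\qquad\Psi=\frac{\rho_0}\rho a(\rho/\rho_0)-a'(\rho/\rho_0).
\end{equation*}
Here $a'\geq0$ and $0\leq\Psi\leq\min\{1,2\rho_0/\rho\}$. Moreover, $\Psi=0$ for $\rho\leq\rho_0$, and $\Psi\geq1/2$ for $2\rho_0\leq\rho\leq3\rho_0$.

Take a cutoff $\chi_1(z)$, equal to one for $\rho\leq1$ and supported in $\{\rho<2\}$. Take also $\eta\in C_c^\infty(B_\theta^k;[0,1])$ with $\eta=1$ on $B_{\theta/2}^k$ and $|D^2\eta|\leq C\theta^{-2}$. Set
\begin{equation*}
 \Xi=\eta\chi_1\Psi\,\tau\otimes\tau.
\end{equation*}
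We apply \eqref{eq exchange} with $\psi=\chi_1\psi_0$. The terms containing derivatives of $\chi_1$ contribute at most $C\rho_0\beta^2$, by \eqref{eq flat}. The term containing $\Pi$ is nonnegative, by \eqref{eq trace}. Using \eqref{eq improved} on the right hand side, we conclude that
\begin{equation}\label{eq upper}
 \int T:\Xi\leq C\theta^{-2}\theta^{n+2}\beta^2+C\rho_0\beta^2\leq C\theta^n\beta^2.
\end{equation}

\medskip
\noindent\emph{Step 6: A lower bound for the angular stress.}
Let $U=\CC_4\cap\{\rho>\rho_0/2\}$ and $E=U\cap\{e>\rho_0^{-4n}\beta^2\}$. By \eqref{eq flat}, and by \eqref{eq proportional} applied to a cutoff for $U$ which vanishes for $\rho\leq\rho_0/4$,
\begin{equation*}
 \mu(U)\leq C\rho_0^{-2}\beta^2,\qquad|\nu|(U)\leq C\rho_0^{-2}\delta\beta.
\end{equation*}
Also $|\Delta\Xi|\leq C\rho_0^{-2}$ and $\dist(\spt\Xi,\partial U)\geq\rho_0/2$. We rescale as in \eqref{eq scaling}, with $r=c\rho_0$ and $b^2=Cr^{-n}\beta^2$. For suitable constants, the rescaled pair satisfies \eqref{eq smallU} with $\eps=\rho_0^9$, because the mass of its Laplacian is at most $Cr^{-n/2}\delta$. The set $E$ corresponds to the level $M=b^{-2}r^2\rho_0^{-4n}\beta^2\geq\rho_0^{-2n}$. We apply Lemma~\ref{lemma sign} and scale back to obtain
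\begin{equation}\label{eq onE}
 \int_ET:\Xi\geq-Cb^2r^k(\rho_0^4+\rho_0^3)\geq-C\rho_0\beta^2.
\end{equation}

On $\spt\Xi\setminus E$, the decomposition \eqref{eq profile} shows that $|Dq|\leq C\rho_0^{-2n}\beta$. Hence, by \eqref{eq remainders} and \eqref{eq parameters},
\begin{equation*}
 \int_{\spt\Xi\setminus E}|Dq|^2\leq C\rho_0^{-2n}\delta^{1/4}\beta^2\leq C\rho_0\beta^2.
\end{equation*}
The logarithm has no angular derivative. Thus \eqref{eq comparable} and \eqref{eq profile} give, on $\spt\Xi$,
\begin{equation*}
 T[\tau]=e-2A[\tau]\geq\Lambda^{-1}|Dw|^2-2\Lambda|Dw\,\tau|^2\geq c\,\frac{|\gamma|^2}{\rho^2}-C\bigl(\beta^2+|Dq|^2\bigr).
\end{equation*}
We have $\int\eta\chi_1\Psi\leq C\rho_0$. Furthermore $|E|\leq C\rho_0^{4n-2}$, so $E$ occupies less than half of the shell $\{|y|<\theta/2,\ 2\rho_0<\rho<3\rho_0\}$, whose volume is $c\theta^k\rho_0^2$. It follows that
\begin{equation}\label{eq offE}
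 \int_{U\setminus E}T:\Xi\geq c\,\theta^{n-2}|\gamma|^2-C\rho_0\beta^2.
\end{equation}
Since $\rho_0\leq\theta^n$, estimates \eqref{eq upper}, \eqref{eq onE} and \eqref{eq offE} give $|\gamma|\leq C\theta\beta$, as claimed.
\end{proof}

\subsection{Summation over scales}

We now add up the flux estimate over all locations and scales.

\begin{lemma}\label{lemma sum}
There is $\eps_1>0$ with the following property. If $(w,A)$ is a stationary pair in $B_2$ such that
\begin{equation*}
 \mu(B_2)\leq1,\qquad|\nu|(B_2)+\|Dw\|_{L^1(B_2)}\leq\eps^2,
\end{equation*}
where $0<\eps\leq\eps_1$, then $\mu(B_1)\leq C\eps^{2\kappa}$.
\end{lemma}

\begin{proof}
Let
\begin{equation*}
 G=\{x\in B_1:\ |\nu|(B_r(x))\leq\eps\mu(B_r(x))\mbox{ for all }r\leq1\}.
\end{equation*}
By \eqref{eq besicovitch}, $\mu(B_1\setminus G)\leq C\eps$, so it suffices to estimate $\int_G|Dw|^2$. Put $K=240\sqrt n$ and $r_j=2^{-j}/(4K)$ for $j\geq0$. Let $G_j$ be a maximal $r_j/4$-separated subset of $G$. Define
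\begin{equation*}
 \osc(x,r)=r\fint_{B_r(x)}\Bigl|Dw-\fint_{B_r(x)}Dw\Bigr|,\qquad\mathcal N(x,r)=r^{-k-1/2}\|\nu\|_{B_r(x)}.
\end{equation*}
Both quantities are invariant under \eqref{eq scaling} with $b=1$.

\medskip
\noindent\emph{Step 1: The energy is controlled by the fluxes.}
We claim that
\begin{equation}\label{eq LP}
 \int_G|Dw|^2\leq C\eps^4+C\sum_{j\geq0}\sum_{x\in G_j}r_j^k\,\mathcal N(x,r_j)^2.
\end{equation}
Set $a_j=\sum_{x\in G_j}r_j^k\osc(x,r_j)^2$. Expand $Dw$ in martingale differences with respect to Lebesgue measure, using a dyadic grid whose cubes of generation $j$ have diameter $r_j/2$. Only cubes meeting $G$ contribute to the values on $G$. Such a cube of generation $j$ lies in $B_{r_j}(x)$ for some $x\in G_j$, and the corresponding difference is bounded by $C\osc(x,r_j)/r_j$. The averages at generation zero are at most $C\eps^2$. By orthogonality,
\begin{equation}\label{eq haar}
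 \int_G|Dw|^2\leq C\eps^4+C\sum_ja_j.
\end{equation}

Next, if $|x'-x|\leq r/4$ and $t\leq1/4$, then
\begin{equation}\label{eq oscdecay}
 \osc(x',tr)\leq Ct^2\osc(x,r)+Ct^{1-n}\mathcal N(x,r).
\end{equation}
To see this, take $x=0$, $r=1$, and $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{3/4}$. By \eqref{eq potential}, $q=\Gamma*(\zeta\nu)$ satisfies $\|Dq\|_{L^1(B_1)}\leq C\mathcal N(0,1)$. The map $w-q$ is harmonic in $B_{3/4}$, so its Hessian is bounded in $B_{1/2}$ by $C(\osc(0,1)+\mathcal N(0,1))$. This proves \eqref{eq oscdecay}.

Let $t=2^{-l}$. Each point of $G_{j+l}$ is within $r_j/4$ of a point of $G_j$, and each point of $G_j$ is used in this way at most $Ct^{-n}$ times. Since $k+4-n=2$, we obtain
\begin{equation*}
 a_{j+l}\leq Ct^2a_j+C(t)\sum_{x\in G_j}r_j^k\,\mathcal N(x,r_j)^2.
\end{equation*}
Fix $l$ so that $Ct^2\leq1/2$. We have $a_j\leq C\eps^4$ for $j<l$. Summing over a finite range of $j$, absorbing, and passing to the limit, we deduce \eqref{eq LP} from \eqref{eq haar}.

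\medskip
\noindent\emph{Step 2: Two summable quantities.}
Write $W_\kappa=\Theta^{\kappa-1}W$. For $x\in G_j$ and $r=r_j$, let
\begin{equation*}
 \mathcal P(x,r)=\sum_{i\geq0}2^{-i}\int_{B_{20r}(x)}W_\kappa(x',2^{1-i}Kr)\,d\mu(x').
\end{equation*}
The balls $B_{20r_j}(x)$, $x\in G_j$, have bounded overlap. By \eqref{eq weighted}, the sum of $\mathcal P(x,r_j)$ over all $j$ and $x\in G_j$ is therefore bounded.

Next consider the measure $\omega=\mu+|\nu|/\eps$ on $B_2$, which has mass at most two. Let $F=(F_1,F_2,F_3)$ be the density of $(\mu,\nu/\eps,|\nu|/\eps)$ with respect to $\omega$, so that $|F|\leq2$. By the one-third trick, there are $3^n$ dyadic grids such that, for each $x$ and $r$, one of them contains a half-open cube $Q=Q(x,r)$ with
\begin{equation*}
 B_{20r}(x)\subset Q\subset B_{Kr}(x).
\end{equation*}
For a dyadic subcube $Q'$ of $Q$, let $D_{Q'}F$ be the martingale difference with respect to $\omega$. On each child of $Q'$, it equals the average of $F$ over that child minus the average over $Q'$. Set
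\begin{equation*}
 \mathcal V(x,r)=\sum_{Q'\subset Q}\Bigl(\frac{\diam Q'}{\diam Q}\Bigr)^{1/2}\|D_{Q'}F\|_{L^2(\omega)}^2.
\end{equation*}
Each cube occurs as $Q(x,r_j)$ for a bounded number of pairs $(j,x)$, and the differences in each grid are orthogonal. Altogether,
\begin{equation}\label{eq carleson}
 \sum_{j\geq0}\sum_{x\in G_j}\bigl(\mathcal P(x,r_j)+\mathcal V(x,r_j)\bigr)\leq C.
\end{equation}

\medskip
\noindent\emph{Step 3: The estimate on one ball.}
By \eqref{eq LP} and \eqref{eq carleson}, it remains to prove that, for $x\in G_j$ and $r=r_j$,
\begin{equation}\label{eq oneball}
 r^k\mathcal N(x,r)^2\leq C\eps^{2\kappa}\bigl(\mathcal P(x,r)+\mathcal V(x,r)\bigr).
\end{equation}
Both sides scale in the same way under \eqref{eq scaling} with $b=1$, so we take $x=0$ and $r=1$ and omit these arguments. Let $\mathcal E=\mu(B_K)$. By monotonicity, $\mathcal E\leq C$. If $\mathcal E=0$, then $\nu=0$ in $B_K$ by the definition of $G$, and there is nothing to prove. Otherwise, we put $c_0=\frac12(2K)^{-k}$ and distinguish two cases.

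\medskip
\noindent\emph{Case 1: $\mu(B_2)<c_0\mathcal E$.}
For $x'\in B_1$, we have $\Theta(x',1)\leq c_0\mathcal E\leq\frac12\Theta(x',2K)$. By \eqref{eq mono}, $W(x',2K)\geq c\,\Theta(x',2K)$, and so $W_\kappa(x',2K)\geq c\,\mathcal E^\kappa$. Hence $\mathcal P\geq c\,\mathcal E^\kappa\mu(B_1)$, and the definition of $G$ gives
\begin{equation*}
 \mathcal N^2\leq C|\nu|(B_1)^2\leq C\eps^2\mathcal E\mu(B_1)\leq C\eps^2\mathcal P.
\end{equation*}

\medskip
\noindent\emph{Case 2: $\mu(B_2)\geq c_0\mathcal E$.}
Let $\gamma=\nu(Q)/\mu(Q)$ and $\gamma'=|\nu|(Q)/\mu(Q)$. By the definition of $G$, we have $|\gamma|\leq\gamma'\leq\eps/c_0$ and $\omega(Q)\leq2\mathcal E$. Let $\phi\in C_c(B_{20})$ with $[\phi]_{C^{1/2}}\leq1$. Since each $D_{Q'}F$ has zero mean,
\begin{equation*}
 \Bigl|\int\phi\Bigl(F-\fint_QF\,d\omega\Bigr)d\omega\Bigr|
 \leq\sum_{Q'\subset Q}(\diam Q')^{1/2}\omega(Q')^{1/2}\|D_{Q'}F\|_{L^2(\omega)}\leq C\sqrt{\mathcal E\mathcal V}.
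\end{equation*}
The combinations $F_2-\eps^{-1}\gamma F_1$ and $F_3-\eps^{-1}\gamma'F_1$ have bounded coefficients and zero mean on $Q$. Therefore
\begin{equation}\label{eq martingale}
 \|\nu-\gamma\mu\|_{B_{20}}+\bigl\||\nu|-\gamma'\mu\bigr\|_{B_{20}}\leq C\eps\sqrt{\mathcal E\mathcal V}.
\end{equation}
Given $s\leq32$, choose $s'=2^{1-i}K\in[s,2s)$. For $x'\in B_{20}$, monotonicity gives $\Theta(x',s')\leq C\mathcal E$, and so $W(x',s)\leq C\mathcal E^{1-\kappa}W_\kappa(x',s')$. Thus
\begin{equation*}
 \int_{B_{20}}W(x',s)\,d\mu(x')\leq\frac Cs\,\mathcal E^{1-\kappa}\mathcal P.
\end{equation*}
It follows that the pair $(w/\sqrt{\mathcal E},A/\mathcal E)$ satisfies the hypotheses of Lemma~\ref{lemma flux}, with $\gamma\sqrt{\mathcal E}$ and $\gamma'\sqrt{\mathcal E}$ in place of $\gamma$ and $\gamma'$, for
\begin{equation*}
 \delta=\frac{\eps\sqrt{\mathcal E}}{c_0}\qquad\mbox{and every $\beta>0$ with}\qquad\beta^2\geq C\Bigl(\frac{\mathcal P}{\mathcal E^{1+\kappa}}+\frac{\mathcal V}{\mathcal E}\Bigr).
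\end{equation*}
Here $\delta\leq\delta_0$ if $\eps_1$ is small. The lemma gives $|\gamma|^2\mathcal E^2\leq C\eps^{2\kappa}(\mathcal P+\mathcal E^\kappa\mathcal V)$. By \eqref{eq martingale}, $\mathcal N\leq C|\gamma|\mathcal E+C\eps\sqrt{\mathcal E\mathcal V}$. Since $\mathcal E\leq C$, this proves \eqref{eq oneball}.
\end{proof}

The theorem now follows from a standard absorption argument; compare \cite[Section 2.8]{Simon}.

\begin{proof}[Proof of Theorem~\ref{thm MS}]
We may take $x_0=0$ and $R=1$. Let $H=|\nu|(B_2)+\|Dw\|_{L^1(B_2)}$ and $\eps\leq\eps_1$. If $H\leq\eps^2\mu(B_2)^{1/2}$, Lemma~\ref{lemma sum} gives $\mu(B_1)\leq C\eps^{2\kappa}\mu(B_2)$ after normalization. Otherwise $\mu(B_1)\leq\eps^{-4}H^2$. The same alternative, applied to an arbitrary ball $B_r(x)\subset B_2$, yields
\begin{equation}\label{eq absorb}
 \mu(B_{r/2}(x))\leq C\eps^{2\kappa}\mu(B_r(x))+C\eps^{-4}r^{-n}H^2.
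\end{equation}
Let $\mathcal S$ be the supremum of $r^n\mu(B_{r/2}(x))$ over these balls; it is finite. Cover $B_{r/2}(x)$ by a bounded number of balls $B_{r/8}(x_i)$ centered in it, and apply \eqref{eq absorb} to each $B_{r/4}(x_i)$. Since $B_{r/2}(x_i)\subset B_2$, we obtain $\mathcal S\leq C\eps^{2\kappa}\mathcal S+C\eps^{-4}H^2$. Fixing $\eps$ small gives $\mu(B_1)\leq CH^2$, which is \eqref{eq MS}.
\end{proof}

\section{H\"older regularity}\label{sec holder}

We now return to a map $u$ and a target $Y$ as in Theorem~\ref{thm main}. For $p,q\in Y$, we choose a shortest geodesic from $p$ to $q$, and denote by $\log_pq$ the vector of length $\sd(p,q)$ in its direction in the tangent cone $T_pY$. We use the following classical facts \cite{BGP,AKP}, in which $C_m\geq1$ depends only on $m$.
\begin{enumerate}[label=(A\arabic*)]
\item For $0<\delta\leq1$, a ball of radius $\delta$ has $\HH^m$-measure at most $C_m\delta^m$, and a $\delta$-separated subset of a ball of radius $10$ has at most $C_m\delta^{-m}$ points.
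\item $T_pY$ is a proper, nonnegatively curved cone of dimension $m$. If two unit vectors in it form the angle $\pi$, then it splits along them as $\R\times Y'$, where $Y'$ is a nonnegatively curved cone of dimension $m-1$.
\item Angles are no smaller than the hyperbolic comparison angles. In particular, for $q,q'\in B_2(p)$,
\begin{gather}
 \sd(q,q')\leq C_m\dist(\log_pq,\log_pq'),\label{eq log}\\
 \sd(q,q')^2\leq\sd(q,p)^2-2\langle\log_pq,\log_pq'\rangle+C_m\sd(p,q')^2.\label{eq firstvariation}
\end{gather}
\item Along unit speed geodesics, the function $h=\cosh\sd(q,\cdot)$ satisfies $h''\leq h$.
\end{enumerate}

\begin{lemma}[Coordinates]\label{lemma coordinates}
There are $N$ and $\Lambda$, depending only on $m$ and $v$, and a map $w\in H^1_\loc(\Om;\R^N)$, such that $(w,A)$ is a stationary pair with constant $\Lambda$ and
\begin{equation}\label{eq onesided}
 \Delta w_i\geq-\Lambda e\qquad\mbox{for }i=1,\dots,N.
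\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be a maximal $\delta$-separated subset of $Y$, where $\delta=\delta(m,v)\in(0,1)$ is chosen below. By (A1) and the volume hypothesis,
\begin{equation}\label{eq count}
 \#(\mathcal Q\cap B_2(p))\geq C_m^{-1}v\,\delta^{-m}\qquad\mbox{for every }p\in Y.
\end{equation}
Also by (A1), we can split $\mathcal Q$ into $N=N(m,\delta)$ classes $\mathcal Q_i$, each of which is $10$-separated. Fix a smooth nondecreasing function $\phi$ on $[0,\infty)$ with $\phi(t)=t^2/2-5$ for $t\leq2$ and $\phi(t)=0$ for $t\geq4$. It is a smooth nondecreasing function of $\cosh t$. By (A4), the functions $f_q=\phi(\sd(q,\cdot))$ are therefore $\lambda$-concave for an absolute constant $\lambda$. Define
\begin{equation*}
 w_i=-\sum_{q\in\mathcal Q_i}f_q\circ u.
\end{equation*}
The functions $f_q$ in each sum have disjoint supports, so $w$ is the composition of $u$ with a bounded Lipschitz map. This gives the first inequality in \eqref{eq comparable}.

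By \eqref{eq outer}, the nonnegative function $g=-f_q\circ u$ satisfies $\Delta g\geq-\lambda e$. Testing with $\eta\min\{g/t,1\}$, where $0\leq\eta\in C_c^\infty(\Om)$, and letting $t\downarrow0$, we improve this to $\Delta g\geq-\lambda e\one_{\{g>0\}}$. Summing over $q\in\mathcal Q_i$ proves \eqref{eq onesided}. In particular, $\Delta w$ is a Radon measure.

It remains to prove the second inequality in \eqref{eq comparable}. Let $x$ be a point where \eqref{eq md} holds and $w$ is approximately differentiable. Let $p=u(x)$, and let $\xi$ satisfy $A(x)[\xi]=1$. We can choose $t_j\downarrow0$ and points $x_j^\pm=x\pm t_j\xi+o(t_j)$ along which the first order expansions of both $u$ and $w$ hold. For $p_j^\pm=u(x_j^\pm)$, we then have
\begin{equation*}
 \sd(p,p_j^\pm)=t_j+o(t_j),\qquad\sd(p_j^+,p_j^-)=2t_j+o(t_j).
\end{equation*}
Along a subsequence, $t_j^{-1}\log_pp_j^\pm$ converge to unit vectors $\zeta^\pm$, which form the angle $\pi$ by (A3). Hence $T_pY=\R\times Y'$, and the first coordinate of a vector $V$ is $\langle V,\zeta^+\rangle=-\langle V,\zeta^-\rangle$.

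Let $q\in\mathcal Q_i\cap B_2(p)$. Near $p$, the function defining $w_i$ equals $5-\sd(q,\cdot)^2/2$. We apply \eqref{eq firstvariation} with $q'=p_j^\pm$, divide by $t_j$, and pass to the limit. This gives $\pm\nabla w_i(x)\cdot\xi\geq\langle\log_pq,\zeta^\pm\rangle$, and hence
\begin{equation*}
 \nabla w_i(x)\cdot\xi=\langle\log_pq,\zeta^+\rangle.
\end{equation*}
Suppose that $|Dw(x)\xi|\leq\delta/(4C_m)$. By \eqref{eq log}, the vectors $\log_pq$ with $q\in\mathcal Q\cap B_2(p)$ are $\delta/C_m$-separated, and their first coordinates have size at most $\delta/(4C_m)$. Their projections to $Y'$ are thus $\delta/(2C_m)$-separated and lie in a ball of radius two. By (A1) in dimension $m-1$, there are at most $C(m)\delta^{1-m}$ of them. This contradicts \eqref{eq count} if $\delta$ is small in terms of $m$ and $v$. Therefore $|Dw(x)\xi|>\delta/(4C_m)$, which completes the proof.
\end{proof}

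\begin{lemma}[Energy decay]\label{lemma decay}
There is $\eps_2=\eps_2(n,N,\Lambda)\in(0,1)$ with the following property. If $(w,A)$ is a stationary pair in $\Om$ satisfying \eqref{eq onesided}, $B_r(x)\subset\subset\Om$, and $\Theta(x,r)\leq\eps_2$, then
\begin{equation*}
 \Theta(x,r/8)\leq(1-\eps_2)\,\Theta(x,r).
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that the statement fails with $\eps_2=1/j$ for every $j\geq2$. After rescaling and normalizing the energy, we obtain stationary pairs $(w_j,A_j)$ in $B_1$ such that $\int_{B_1}w_j=0$ and
\begin{equation}\label{eq sequence}
 \mu_j(B_1)=1,\qquad\Theta_j(0,1/8)\longrightarrow1,\qquad\Delta w_{j,i}\geq-\Lambda j^{-1/2}e_j.
\end{equation}
Let $U=B_1\setminus\overline{B_{1/8}}$. By \eqref{eq mono} and \eqref{eq comparable}, the radial derivatives $\partial_rw_j$ tend to zero in $L^2(U)$. For radial $0\leq\phi\in C_c^\infty(U)$, the last inequality in \eqref{eq sequence} gives
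\begin{equation*}
 \int\phi\,d|\Delta w_{j,i}|\leq-\int\partial_r\phi\,\partial_rw_{j,i}+2\Lambda j^{-1/2}\int\phi\,d\mu_j\longrightarrow0.
\end{equation*}
Thus $|\Delta w_j|\to0$ on compact subsets of $U$. Along a subsequence, $w_j$ converges weakly in $H^1(U)$ to a harmonic map with zero radial derivative, and such a map is constant. Locally in $U$, we can write $w_j$ as the sum of a Newtonian potential which tends to zero in $W^{1,1}$ and a harmonic map which converges to this constant. Hence $Dw_j\to0$ in $L^1_\loc(U)$.

Theorem~\ref{thm MS} and a finite covering now imply that $\mu_j(B_{1/2}\setminus B_{1/4})\to0$. However, \eqref{eq sequence} and monotonicity show that this quantity tends to $2^{-k}-4^{-k}$, which is positive because $n\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $w$ be given by Lemma~\ref{lemma coordinates}, and let $\eps_0$ be the corresponding constant $\eps_2$. Suppose that $R^{2-n}\mu(B_{2R}(x_0))\leq\eps_0$. For $x\in B_R(x_0)$ and $r\leq R$, monotonicity gives $\Theta(x,r)\leq\eps_0$. Iterating Lemma~\ref{lemma decay}, we find $\alpha=\alpha(n,m,v)\in(0,1)$ such that
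\begin{equation}\label{eq morrey}
 \Theta(x,r)\leq C\Bigl(\frac rR\Bigr)^{2\alpha}R^{2-n}\mu(B_{2R}(x_0))\qquad\mbox{for }x\in B_R(x_0)\mbox{ and }r\leq R.
\end{equation}
For each $q\in Y$, we have $|\nabla\,\sd(u,q)|^2\leq e$. Morrey's growth lemma therefore gives \eqref{eq mainbound} for the function $\sd(u,q)$, with a constant independent of $q$. Letting $q$ range over a countable dense set, we obtain \eqref{eq mainbound} for a representative of $u$.

Finally, let $\Sigma=\{x\in\Om:\Theta(x,0+)>0\}$. Since $e\in L^1_\loc(\Om)$, this set is $\HH^{n-2}$-null \cite[Section 2.4.3]{EG}. If $x_0\notin\Sigma$, the smallness assumption holds for some $R>0$. Then $u$ is H\"older continuous in $B_R(x_0)$, and \eqref{eq morrey} shows that this ball does not meet $\Sigma$. In particular, $\Sigma$ is relatively closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor cones}]
Let $m$ be the dimension of $Y$. By the Bishop--Gromov inequality,
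\begin{equation*}
 \HH^m(B_1(p))\geq\lim_{R\to\infty}R^{-m}\HH^m(B_R(p))=\HH^m(B_1(o))>0
\end{equation*}
for every $p\in Y$, so Theorem~\ref{thm main} applies. The additional hypothesis gives
\begin{equation*}
 \frac d{dr}\fint_{\partial B_r(x)}\sd(u,o)^2=\frac2{|\partial B_1|}\,\frac{\Theta(x,r)}r.
\end{equation*}
If $\Theta(x,0+)$ were positive, these nonnegative averages would tend to $-\infty$ as $r\downarrow0$. Hence $\Sigma$ is empty.
\end{proof}

\end{document}
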